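# Efficient estimation from noisy differences on a lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the differences of an unknown function across the edges of a $d$-dimensional grid are observed with independent errors, least squares estimates a contrast with variance $\sigma^2$ times its effective resistance. The Cramér–Rao bound replaces the error variance $\sigma^2$ by the inverse Fisher information $1/I$. We determine where between these values the minimax risk lies. For $d\ge2$, for every symmetric, positive, log-concave error density with finite Fisher information, and for all contrasts whose resistance is large relative to their squared norm, the minimax risk is asymptotically $\sigma_*^2$ times the resistance. The constant has two dual variational formulae, and $1/I<\sigma_*^2<\sigma^2$ unless the errors are Gaussian. We construct an estimator that attains this risk without knowledge of the error law, and we prove a Bernstein–von Mises theorem with the same constant. On the $N\times N$ grid, the minimax mean squared error per site is asymptotic to $\sigma_*^2\log N/(2\pi)$.

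## 1 Introduction

Many quantities can be measured only relative to one another. Heights in a levelling survey, clock offsets in a sensor network and the phase of an optical wavefront are all recovered from noisy differences between neighbouring sites. In the basic model, $\theta$ is an unknown function on $\Lambda_N:=\{0,\ldots,N-1\}^d$, where $d\ge2$, and for each nearest-neighbour edge $e$ from $x$ to $y$ we observe
$$Y_e=\theta(y)-\theta(x)+\varepsilon_e.\tag{1}$$
The errors are independent and identically distributed. Since the orientation of an edge is a convention, we take their law to be symmetric.

The estimable linear functionals are the *contrasts* $\langle a,\theta\rangle$, where $a\neq0$ and $\sum_xa(x)=0$. Write $\mathsf L$ for the graph Laplacian and $\rho(a):=\langle a,\mathsf L^+a\rangle$. When the contrast is $\theta(y)-\theta(x)$, this is the effective resistance between $x$ and $y$. Least squares and the Cramér–Rao inequality show that the minimax risk $\mathcal M_N(a):=\inf_{\hat T}\sup_\theta\mathbb E_\theta(\hat T-\langle a,\theta\rangle)^2$ satisfies
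$$\rho(a)/I\le\mathcal M_N(a)\le\sigma^2\rho(a).\tag{2}$$
The two sides agree only for Gaussian errors. They differ by a factor of two for Laplace errors, and their ratio can be arbitrarily large.

In a regular linear model of fixed dimension, the lower bound is asymptotically attained. In (1), however, there is one parameter for every $d$ observations. Individual errors cannot be estimated consistently, so the usual likelihood expansions are unavailable. As far as we know, the asymptotic minimax constant has not been found for any non-Gaussian error law, and it has been open whether either side of (2) is sharp.

We answer this question for positive log-concave densities with finite Fisher information. The relevant regime is that in which
$$\gamma(a):=\rho(a)/\|a\|^2$$
is large. It includes smooth contrasts in every dimension, and differences between distant sites in the plane. Theorems 3 and 4 show that in this regime
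$$\frac{\mathcal M_N(a)}{\rho(a)}\to\sigma_*^2,\qquad\text{where }\ \frac1I<\sigma_*^2<\sigma^2\ \text{ for non-Gaussian errors.}$$
Thus least squares is inefficient, and the Cramér–Rao bound is unattainable. The constant depends only on $d$ and the error law. Theorem 1 shows that it is achieved by a single procedure that does not know this law.

The reason for a third constant is as follows. Sums of the data around cycles are free of $\theta$, and nonlinear functions of these sums can serve as control variates. Every control variate gives an upper bound on the risk. In the other direction, one may perturb the parameter by an amount that depends on the nearby errors, and every such perturbation gives a lower bound of Cramér–Rao type. Our main technical result, Theorem 2, is that the best local bounds of these two kinds coincide.

Section 2 develops the estimator and Section 3 states the results. Section 4 describes the limits of the theory. Proofs are in the Appendix.

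### 1.1 Related work

Linear estimation in (1) has been studied in optics (Fried, 1977; Hudgin, 1977) and in clock synchronisation (Karp et al., 2003). Barooah and Hespanha (2007, 2009) determined how the variance of the best linear unbiased estimator grows on lattice-like graphs. Abbe et al. (2018, Section 4) computed the least squares risk on the torus, which is $\sigma^2\log N/(2\pi)+O(1)$ per site in the plane. Cramér–Rao bounds in terms of the Laplacian were given by Howard et al. (2010), and by Boumal et al. (2014) for rotations under a broad class of error laws.

For linear models of proportional dimension, exact risks and optimal losses are known under random designs (Bean et al., 2013; Donoho and Montanari, 2016). Lei et al. (2018) proved asymptotic normality of $M$-estimators for a class of fixed designs. These works do not give an efficiency bound for the design in (1).

Adaptation to an unknown error law goes back to Stone (1975) and Bickel (1982). Young, Shah and Samworth (2026) remove the bias of an estimated score in nonparametric regression by balancing local weights against weights of opposite sign in a wider window. The return cycles of Section 2.2 are a lattice form of that device.

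The posterior in (1) is a disordered gradient interface on the Nishimori line. For interfaces without disorder, Gaussian limits were proved by Naddaf and Spencer (1997) for uniformly convex potentials, by Armstrong and Wu (2023) for the solid-on-solid model, and by Buchholz et al. (2026) for a non-convex class. We use several ideas from this area:

- the energy form of Helffer and Sjöstrand (1994);
- the control of a degenerate conductance through the motion of its environment (Mourrat and Otto, 2016; Dario, 2024);
- the Hilbert space of fluctuations, and the strategy of decomposing a current within it (Spohn, 1991; Varadhan, 1993).

### 1.2 Notation

The edge $(x,i)$, called an $i$-edge, has tail $x\in\mathbb Z^d$ and head $x+\mathbf e_i$. Let $E_N$ be the set of edges with both endpoints in $\Lambda_N$, and let $B_\ell:=\{-\ell,\ldots,\ell\}^d$. We write $\nabla_{(x,i)}h:=h(x+\mathbf e_i)-h(x)$ and $\nabla^*$ for the adjoint, so that $\mathsf L=\nabla^*\nabla$ on $\Lambda_N$. Functions on $E_N$ are extended by zero, and $j(x):=(j(x,i))_{i\le d}$. The Euclidean norm is $\|\cdot\|$ and the $L^2(\mathbb P)$ norm is $\|\cdot\|_2$. The eigenvalues of $\mathsf L$ give $1/(4d)\le\gamma(a)\le N^2$.

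We define errors on all edges of $\mathbb Z^d$, put $\xi_i:=\varepsilon_{(0,i)}$, and write $\tau_x$ for translation by $x$. A *local function* is a square-integrable function of finitely many errors. A *cycle* is a finitely supported edge function $b$ with $\nabla^*b=0$. A *cycle function* is a local function of finitely many cycle sums $\langle b,\varepsilon\rangle$. The cycle sums supported in $E_N$ generate a $\sigma$-field $\mathcal C_N$.

Constants $C$ may change between occurrences. They depend only on $d$ and the error law, unless a subscript indicates otherwise.

## 2 The cycle-corrected estimator

### 2.1 Motivation: least squares and the information in cycles

Let $j_a:=\nabla\mathsf L^+a$ on $E_N$. The least squares estimator of $\langle a,\theta\rangle$ is $\langle j_a,Y\rangle$, and $\|j_a\|^2=\rho(a)$. For a cycle $b$ we have $\langle b,Y\rangle=\langle b,\varepsilon\rangle$, so cycle functions are observable. We may therefore replace $Y_{(x,i)}$ by $Y_{(x,i)}-\tau_xc_i$, for centred cycle functions $c_i$, before applying least squares.

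When $\gamma(a)$ is large, the weights $j_a$ vary slowly. The variance of the corrected estimator is then governed by the semi-inner product
$$\langle f,g\rangle_*:=\sum_{x\in\mathbb Z^d}\operatorname{Cov}(f,\tau_xg)$$
on local functions. Let $\mathcal H$ be the Hilbert space obtained by taking the quotient and completing. Translations act trivially on $\mathcal H$, and $\|f\|_*^2=\lim_mm^{-d}\operatorname{Var}\sum_{x\in\Lambda_m}\tau_xf$. Splitting this sum into residue classes modulo $n$ shows that
$$\|f\|_*\le n^{d/2}\|f\|_2\quad\text{if }f\text{ depends only on the errors in }E_n.\tag{3}$$

Let $\mathcal H_C$ be the closure of the cycle functions in $\mathcal H$, and let $r_i$ be the projection of $\xi_i$ onto $\mathcal H_C^\perp$. Define
$$\sigma_*^2:=\|r_1\|_*^2=\inf_{c}\|\xi_1-c\|_*^2,\tag{4}$$
where the infimum is over cycle functions. Since the errors are symmetric, coordinate permutations and reflections act as isometries of $\mathcal H$ that preserve $\mathcal H_C$. Hence
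$$\langle r_i,r_k\rangle_*=\sigma_*^2\mathbb 1_{\{i=k\}}.\tag{5}$$

### 2.2 Return cycles

Enumerate the rational-valued cycles as $b_1,b_2,\ldots$, in such a way that $b_m$ is supported on edges with tails in $B_m$. Put $s_m:=\sin\langle b_m,\varepsilon\rangle$. We wish to regress $\xi_i$ on $s_1,\ldots,s_M$ in $\mathcal H$. The difficulty is that $\langle\xi_i,s_m\rangle_*$ involves the unobserved errors.

To remove it, fix any $k\ne i$. Each line in direction $i$ through $B_M$ contains a directed segment from $x_i=-M-1$ to $x_i=M+1$. Close this segment into a rectangle by returning along its translate by $(2M+1)\mathbf e_k$. Let $w_i$ be the sum of the unit flows around these rectangles.

Then $w_i$ is a cycle. Among edges with tails in $B_M$, it equals one on the $i$-edges and zero on the others. Its remaining edges carry errors that are independent of $s_m$, so
$$\langle\xi_i,s_m\rangle_*=\mathbb E\{s_m\langle w_i,Y\rangle\},\qquad m\le M.\tag{6}$$
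The return flow thus cancels $\theta$ without changing the covariance.

> **Algorithm 1** (Cycle-corrected least squares).
>
> *Input:* data $Y$ and an integer $M$ with $N\ge16M$.
>
> Put $\Lambda^\circ:=\{x:x+B_{4M}\subseteq\Lambda_N\}$ and $s(x):=(\sin\langle\tau_xb_m,Y\rangle)_{m\le M}$. Write $\operatorname{av}$ for the average over $x\in\Lambda^\circ$.
>
> 1. Let $\hat\Gamma$ be the symmetric positive semidefinite matrix nearest in Frobenius norm to $\operatorname{av}\sum_{z\in B_{2M}}s(x)s(x+z)^\top$.
> 2. For each $i$, let $\hat\lambda_i:=\operatorname{av}\,s(x)\langle\tau_xw_i,Y\rangle$.
> 3. Let $\hat\beta_i$ be the projection of $(\hat\Gamma+M^{-1}\mathrm{Id})^{-1}\hat\lambda_i$ onto the centred ball of radius $M$.
> 4. Set $Z_{(x,i)}:=Y_{(x,i)}-\hat\beta_i^\top s(x)$ for $x\in\Lambda^\circ$, and $Z_e:=Y_e$ on the other edges of $E_N$.
>
> *Output:* $\hat\theta:=\mathsf L^+\nabla^*Z$.

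## 3 Main results

**Assumption 1.** The error law is symmetric, with variance $\sigma^2\in(0,\infty)$.

**Assumption 2.** The errors have density $p=e^{-V}$, where $V:\mathbb R\to\mathbb R$ is convex. With $\psi:=V'$, the Fisher information $I:=\mathbb E\psi(\xi_1)^2$ is finite.

Assumption 1 is in force throughout. Assumption 2 is used for lower bounds. It requires neither smoothness nor strict convexity, and it covers the Laplace, logistic and Huber densities.

### 3.1 Guarantees for the estimator

**Theorem 1.** *There are numbers $v_M\to\sigma_*^2$ and a constant $C$ such that, for all $M\ge\sigma^2$, all $N\ge16M$, all $\theta$ and all contrasts $a$,*
$$\mathbb E_\theta\langle a,\hat\theta-\theta\rangle^2\le\bigl\{v_M+CM^C\gamma(a)^{-1/4}\bigr\}\rho(a).$$

In particular, if $M\to\infty$ with $M\le\log\gamma(a)$, then the risk is at most $(\sigma_*^2+o(1))\rho(a)$. This conclusion does not require the errors to have a density.

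### 3.2 The minimax constant

We now describe the objects that give lower bounds. Write $\partial_e$ for differentiation in $\varepsilon_e$, and define
$$D_x:=\sum_e(\nabla_e\mathbb 1_x)\partial_e,\qquad D_x^*\phi:=-D_x\phi+\phi\sum_e(\nabla_e\mathbb 1_x)\psi(\varepsilon_e).$$
Thus $D_x$ differentiates in the direction of raising the single site $x$, and $D_x^*$ is its adjoint. Let $\mathcal D$ be the space of smooth local functions that are bounded and have bounded derivatives. Put $\psi_i:=\psi(\xi_i)$, and let $\mathcal H_S$ be the closed span of $\psi_1,\ldots,\psi_d$ and $\{D_0^*\phi:\phi\in\mathcal D\}$.

**Theorem 2.** *Under Assumption 2, $\mathcal H_S\perp\mathcal H_C$ and $r_i\in\mathcal H_S$ for each $i$. More precisely,*
$$\inf_{\phi\in\mathcal D}\|r_i-\sigma_*^2\psi_i-D_0^*\phi\|_*=0.\tag{7}$$

In words, each error is, to any desired accuracy in $\mathcal H$, the sum of an observable term and a score that is orthogonal to everything observable. This identifies the minimax risk.

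**Theorem 3.** *Under Assumption 2,*
$$\lim_{t\to\infty}\ \sup_{N}\ \sup_{a:\gamma(a)\ge t}\Bigl|\frac{\mathcal M_N(a)}{\rho(a)}-\sigma_*^2\Bigr|=0.$$

Theorems 1 and 3 show that not knowing the error law costs nothing asymptotically. The next result locates the constant.

**Theorem 4.**

*(i) We have $\sigma_*^2\le\sigma^2$, with equality if and only if the errors are Gaussian.*

*(ii) Under Assumption 2,*
$$1/\sigma_*^2=\inf_{\phi\in\mathcal D}\|\psi_1+D_0^*\phi\|_*^2\le I,$$
*and $1/\sigma_*^2=I$ if and only if the errors are Gaussian.*

*(iii) Under Assumption 2, $\sigma_*^2$ is non-increasing in $d$ and tends to $1/I$ as $d\to\infty$.*

The same constant governs distributional limits. Let $\hat\theta^{\mathrm P}$ be the Pitman estimator, that is, the posterior mean under the flat prior on $\{\theta:\sum_x\theta(x)=0\}$.

**Theorem 5.** *Suppose that Assumption 2 holds and that $\gamma(a_N)\to\infty$. Then the posterior law of $\rho(a_N)^{-1/2}\langle a_N,\theta-\hat\theta^{\mathrm P}\rangle$ converges to $\mathcal N(0,\sigma_*^2)$ in total variation, in probability. If also $M\to\infty$ with $M\le\log\gamma(a_N)$, then*
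$$\frac{\langle a_N,\hat\theta-\hat\theta^{\mathrm P}\rangle}{\rho(a_N)^{1/2}}\xrightarrow{L^2}0,\qquad\frac{\langle a_N,\hat\theta-\theta\rangle}{\rho(a_N)^{1/2}}\xrightarrow{d}\mathcal N(0,\sigma_*^2).$$

**Corollary 6.** *Let $d=2$ and suppose that Assumption 2 holds.*

*(i) If $\|x_N-y_N\|\to\infty$, then the minimax risk for $\theta(y_N)-\theta(x_N)$ is asymptotic to $\sigma_*^2$ times the effective resistance between $x_N$ and $y_N$.*

*(ii) Over $\theta$ with $\sum_x\theta(x)=0$,*
$$\inf_{\tilde\theta}\sup_\theta\frac1{N^2}\mathbb E_\theta\|\tilde\theta-\theta\|^2=\bigl(1+o(1)\bigr)\frac{\sigma_*^2}{2\pi}\log N.$$
*Algorithm 1 attains this risk whenever $M\to\infty$ with $M\le\log\log N$.*

## 4 Extensions

**Beyond Assumption 2.** Theorems 1 and 4(i) improve on least squares for every non-Gaussian symmetric law with finite variance. We do not prove a matching lower bound outside Assumption 2. In particular, uniform errors and non-log-concave errors remain open.

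**Beyond symmetric errors.** The proof that $r_i\in\mathcal H_S$ uses only that the errors are centred. Without symmetry, the Gram matrix in (5) need not be scalar. We expect the minimax risk then to be the resistance of the corresponding anisotropic medium, but we have not carried this out.

**Local contrasts.** Contrasts with bounded $\gamma(a)$, such as two-point differences when $d\ge3$, are not covered by Theorem 3.

## 5 Discussion

On a lattice, the benchmark for efficiency is an effective variance that reflects both the error law and the supply of cycles. On a path there are no cycles and it equals $\sigma^2$. It reaches the classical value $1/I$ only in the limit of high dimension. We know of no closed form in the non-Gaussian case, but any trial functions in (4) and Theorem 4(ii) give two-sided bounds, and these can be made arbitrarily tight. Our tuning of $M$ is conservative, and we have not studied finite-sample performance.

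## Appendix A. Proof of Theorem 1

For a finitely supported edge function $j$ and centred local functions $g=(g_1,\ldots,g_d)$, put
$$U[j,g]:=\sum_{x,i}j(x,i)\tau_xg_i,\qquad\|\partial j\|^2:=\sum_k\|\tau_{\mathbf e_k}j-j\|^2.$$

*Proof of Theorem 1.* Let $s:=s(0)$, which is centred by symmetry. Define
$$\Gamma:=(\langle s_m,s_{m'}\rangle_*)_{m,m'\le M},\qquad\lambda_i:=(\langle\xi_i,s_m\rangle_*)_{m\le M},\qquad\beta_i:=(\Gamma+M^{-1}\mathrm{Id})^{-1}\lambda_i,$$
and $g_i:=\xi_i-\beta_i^\top s$. The vector $\beta_i$ minimises $\|\xi_i-\beta^\top s\|_*^2+\|\beta\|^2/M$. Comparison with $\beta=0$ gives $\|\beta_i\|\le\sigma M^{1/2}\le M$.

*Approximation.* The map $\varepsilon\mapsto-\varepsilon$ induces an isometry of $\mathcal H$ that preserves $\mathcal H_C$ and negates $\xi_i$. The infimum in (4) may therefore be restricted to odd cycle functions.

Consider an odd function of finitely many rational cycle sums. It is orthogonal in $L^2$ to the cosines of their rational combinations. If it is also orthogonal to the sines, it vanishes, by uniqueness of Fourier transforms. With (3), this shows that every odd cycle function lies in the $\mathcal H$-closure of the span of the $s_m$.

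Hence $\|g_i\|_*\to\sigma_*$ as $M\to\infty$. Since $g_i-r_i\in\mathcal H_C$, it follows that $g_i\to r_i$ in $\mathcal H$. By (5), the largest eigenvalue $v_M$ of $(\langle g_i,g_k\rangle_*)$ tends to $\sigma_*^2$.

*Estimation.* By (6), the averages in steps 1 and 2 of the algorithm are unbiased for $\Gamma$ and $\lambda_i$. Their summands have second moments at most $CM^C$ and dependence range at most $8M$. Since $|\Lambda^\circ|\ge(N/2)^d$, their mean squared errors are at most $CM^CN^{-d}$. The projections in steps 1 and 3 are contractions that fix $\Gamma$ and $\beta_i$, so
$$\|\hat\beta_i-\beta_i\|\le M\bigl(\|\hat\lambda_i-\lambda_i\|+M\|\hat\Gamma-\Gamma\|_{\mathrm F}\bigr).$$
Since also $\|\hat\beta_i-\beta_i\|\le2M$, we obtain $\mathbb E\|\hat\beta_i-\beta_i\|^4\le CM^CN^{-d}$.

*Risk.* Normalise so that $\rho(a)=1$. Put $j:=j_a$, $j^\circ:=j\mathbb 1_{\Lambda^\circ}$ and $\gamma:=\gamma(a)$. Then
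$$\langle a,\hat\theta-\theta\rangle=U[j^\circ,g]+U[j-j^\circ,\xi]-\sum_i(\hat\beta_i-\beta_i)^\top\sum_xj^\circ(x,i)s(x).$$
By Lemma 7 below, the first term has second moment at most $v_M+CM^C\gamma^{-1/4}$, and the second has $L^2$ norm at most $CM\gamma^{-1/4}$.

Split $\sum_xj^\circ(x,i)s(x)$ into residue classes modulo $2M+1$. Each class is a weighted sum of independent, bounded, centred vectors, so the whole sum has $L^4$ norm at most $CM^C$. By Cauchy–Schwarz, the third term has $L^2$ norm at most $CM^CN^{-d/4}\le CM^C\gamma^{-1/4}$. Combining the three bounds proves the theorem. ∎

**Lemma 7.** *Let $\rho(a)=1$, $j:=j_a$ and $\gamma:=\gamma(a)$. For $\ell\ge1$, let $j^\circ$ be the restriction of $j$ to $\{x:x+B_\ell\subseteq\Lambda_N\}$. Then*
$$\|j-j^\circ\|+\|\partial j^\circ\|\le C\ell\gamma^{-1/4}.$$
*If $g_1,\ldots,g_d$ are centred and depend only on edges with tails in $B_\ell$, then*
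$$\Bigl|\operatorname{Var}U[j^\circ,g]-\sum_{x,i,k}j^\circ(x,i)j^\circ(x,k)\langle g_i,g_k\rangle_*\Bigr|\le C\ell^{d+2}\gamma^{-1/4}\max_i\|g_i\|_2^2.$$

*Proof.* Let $h:=\mathsf L^+a$, and write $\mathsf L=\sum_i\mathsf L_i$, where $\mathsf L_i$ is the path Laplacian in coordinate $i$. Consider the contributions to $\|\partial j\|^2$.

Differences of $j(\cdot,i)$ in direction $i$ contribute $\|\mathsf L_ih\|^2$. For $k\ne i$, differences in direction $k$ between two edges of $E_N$ contribute $\langle\mathsf L_ih,\mathsf L_kh\rangle$. These contributions sum to $\|\mathsf Lh\|^2=\|a\|^2=\gamma^{-1}$.

The remaining terms are $j(x,i)^2$ with $x_k\in\{0,N-1\}$ and $k\ne i$. A sequence $f_0,\ldots,f_{N-1}$ satisfies $\max_mf_m^2\le\|f\|^2/N+2\|f\|\|\nabla f\|$. Applying this along lines in direction $k$ bounds these terms by $C(N^{-1}+\gamma^{-1/2})$. Hence $\|\partial j\|\le C\gamma^{-1/4}$.

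If $x\in\Lambda_N$ and $x+B_\ell\not\subseteq\Lambda_N$, then $j$ vanishes at one of the points $x\pm\ell\mathbf e_k$. Telescoping gives $\|j-j^\circ\|\le C\ell\|\partial j\|$, and the first claim follows.

Finally,
$$\operatorname{Var}U[j^\circ,g]=\sum_{z\in B_{2\ell}}\sum_{x,i,k}j^\circ(x,i)j^\circ(x+z,k)\operatorname{Cov}(g_i,\tau_zg_k).$$
Replace $j^\circ(x+z,k)$ by $j^\circ(x,k)$, and use $\|\tau_zj^\circ-j^\circ\|\le C\ell\|\partial j^\circ\|$. ∎

## Appendix B. Proof of Theorem 2

We use integration by parts in the following form. Let $v$ be a finitely supported edge function. If a local function $G$ is absolutely continuous along lines parallel to $v$, with $\partial_vG\in L^2$, then
$$\mathbb E\,\partial_vG=\mathbb E\Bigl\{G\sum_ev_e\psi(\varepsilon_e)\Bigr\}.\tag{8}$$
This holds because $G$ times the joint density, and the derivative of this product, are integrable along almost every such line.

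When we work in a cube $\Lambda_n$, the sums defining $D_x$ and $D_x^*$ are restricted to $E_n$. This changes nothing at interior sites. For a family $\chi=(\chi_x)_{x\in\Lambda_n}$ of functions in $\mathcal D$ depending on the errors in $E_n$, define
$$S(\chi):=\sum_xD_x^*\chi_x.$$
By (8), for $G$ differentiable in the directions $\nabla\mathbb 1_x$,
$$\mathbb E\{GS(\chi)\}=\mathbb E\sum_x\chi_xD_xG.\tag{9}$$
For smooth $G$, the right side equals $\mathbb E\sum_e\partial_eG\,\nabla_e\chi$. Cycle sums are annihilated by every $D_x$, so $\mathbb E\{S(\chi)\mid\mathcal C_n\}=0$.

By convexity, $\nu(dt):=p(t)\,d\psi(t)$ is a non-negative measure. Integration by parts shows that its mass is $I$. Let $\nu_e$ be the product law of the errors in $E_n$, with the factor at $e$ replaced by $\nu$. Define the energy
$$\mathcal E(\chi):=\sum_{e\in E_n}\int(\nabla_e\chi)^2\,d\nu_e+\sum_{x,y\in\Lambda_n}\mathbb E(D_y\chi_x)^2.$$

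Call a site *$A$-good* if $|\varepsilon_f|\le A$ for all edges $f\in E_n$ incident to it. Call an edge $A$-good if at least one of its endpoints is $A$-good, and bad otherwise. A given edge is bad with probability at most $q(A):=2d\,\mathbb P(|\xi_1|>A)$. Let $Q:=\Lambda_n\cap[n/3,2n/3]^d$. Lemmas 8–11 are stated and proved after the main argument.

*Proof of Theorem 2.* A cycle function is unchanged when a gradient is added to $\varepsilon$. Both $\nabla\mathbb 1_x$ and the indicator of the $k$-edges are gradients. Hence (8) gives $\mathcal H_S\perp\mathcal H_C$. It also gives
$$\langle\xi_k,\psi_i\rangle_*=\mathbb 1_{\{i=k\}},\qquad\langle\xi_k,D_0^*\phi\rangle_*=\mathbb E\phi\sum_x\nabla_{(x,k)}\mathbb 1_0=0.\tag{10}$$

Suppose we know that $r_i\in\mathcal H_S$. Then $r_i$ is a limit of elements $\sum_kt_k\psi_k+D_0^*\phi$. Pairing with $\xi_k$, and using (5) and (10), shows that $t_k\to\sigma_*^2\mathbb 1_{\{i=k\}}$. This gives (7). It remains to prove that $r:=r_i$ belongs to $\mathcal H_S$.

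**Step 1: the residual in a cube.** Let $F_n$ be the sum of the errors on the $i$-edges of $E_n$, and put $R_n:=F_n-\mathbb E(F_n\mid\mathcal C_n)$. Fix $\eta\in C_c^\infty((1/3,2/3)^d)$ with $\int\eta=1$, and write $\eta_x:=\eta(x/n)$. For a local function $g$, put $G_n:=\sum_x\eta_x\tau_xg$. Then $n^{-d}\operatorname{Var}G_n\to\|g\|_*^2\int\eta^2$. We claim that
$$n^{-d}\,\mathbb E(G_nR_n)\to\langle g,r\rangle_*.\tag{11}$$

In $\mathcal H$, the element $R_n$ equals $n^{d-1}(n-1)\xi_i$ minus a cycle function. By (3), therefore,
$$\|R_n\|_2^2\ge(1+o(1))\,n^d\|r\|_*^2.$$
Given $\delta>0$, choose a centred cycle function $c$ with $\|\xi_i-c-r\|_*\le\delta$. Let $W_n:=F_n-\sum_x\tau_xc$, where the sum is over those $x$ for which the translated cycles lie in $E_n$. Then
$$\|W_n\|_2^2\le n^d\bigl(\|r\|_*^2+\delta^2+o(1)\bigr),\qquad n^{-d}\,\mathbb E(G_nW_n)\to\langle g,\xi_i-c\rangle_*.$$
Since $W_n-R_n$ is $\mathcal C_n$-measurable, Pythagoras' theorem gives $\|W_n-R_n\|_2^2\le n^d(\delta^2+o(1))$. Letting $\delta\to0$ proves (11).

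**Step 2: a potential and its truncation.** By Lemmas 8 and 9, there are $u_x\in C_c^\infty(\mathbb R^{E_n})$ such that
$$\|S(u)-R_n\|_2\le1,\qquad\mathcal E(u)=\|S(u)\|_2^2\le Cn^d.\tag{12}$$
For large $A$, Lemma 10 shows that $m_e:=\|\mathbb 1_{\{e\text{ is }A\text{-good}\}}\nabla_eu\|_2$ satisfies
$$\sum_em_e^2\le C_An^d.\tag{13}$$

Fix $K\ge1$. Let $T$ be a smooth function with $0\le T'\le1$, $|T|\le2Kn$ and $T(t)=t$ for $|t|\le Kn$. Define
$$\chi_x:=\frac1{|Q|}\sum_{y\in Q}T(u_x-u_y).$$
Then $\chi_x\in C_c^\infty$ and $|\nabla_e\chi|\le|\nabla_eu|$. Moreover,
$$(D_z\chi_x)^2\le2(D_zu_x)^2+\frac2{|Q|}\sum_{y\in Q}(D_zu_y)^2.$$
Hence $\mathcal E(\chi)\le Cn^d$, with $C$ independent of $K$. The family $\eta\chi:=(\eta_x\chi_x)$ satisfies $|\nabla_e(\eta\chi)|\le C|\nabla_e\chi|+CK$. Since $\nu$ has finite mass, $\mathcal E(\eta\chi)\le CK^2n^d$.

Let $\mathcal G$ consist of all functions in $C_c^\infty(\mathbb R^J)$, where $J$ is the set of all edges incident to some finite set of sites. By (3), $\mathcal G$ is dense in $\mathcal H$. For $g\in\mathcal G$, put $\alpha_n(g):=n^{-d}\,\mathbb E\{G_nS(\chi)\}$. Cauchy–Schwarz and Lemma 8 give
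$$\limsup_n|\alpha_n(g)|\le C\|g\|_*,\quad\text{with }C\text{ independent of }K.\tag{14}$$

**Step 3: representing $\alpha_n$ by an element of $\mathcal H_S$.** Since $\eta$ vanishes near the boundary, $P_n:=n^{-d}S(\eta\chi)$ belongs to $\mathcal H_S$. By (3) and Lemma 8, $\|P_n\|_*\le CK$. For $g\in\mathcal G$ and large $n$, (9) gives
$$\langle g,P_n\rangle_*-\alpha_n(g)=n^{-d}\sum_{y,z}(\eta_y-\eta_{y-z})\,\mathbb E\{\chi_y\,\tau_{y-z}D_zg\}.$$
Only finitely many $z$ contribute, and $|\chi_y|\le2Kn$. Write $\eta'$ for the gradient of $\eta$. By Taylor expansion, the right side equals
$$n^{-d}\sum_y\mathbb E(X_y^\top\tau_yw)+o(1),\qquad X_y:=\frac{\chi_y}n\,\eta'(y/n),\qquad w:=\sum_zz\,\tau_{-z}D_zg.$$
Here $w$ is a bounded, $\mathbb R^d$-valued local function, and $\|X_y\|\le CK$. By (8),
$$\mathbb Ew_k=\sum_x\mathbb E\,\partial_{(x,k)}g=\langle g,\psi_k\rangle_*.$$

We next show that $w$ may be replaced by its mean. We have $\mathbb E|\nabla_e\chi|/n\le4Kq(A)+m_e/n$. Using (13), and letting $n\to\infty$ and then $A\to\infty$, we find that
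$$n^{-d}\sum_y\mathbb E\|X_{y+\mathbf e_k}-X_y\|\to0.$$
Put $\bar w:=w-\mathbb Ew$. For fixed $\ell$, summation by parts now yields
$$\Bigl|n^{-d}\sum_y\mathbb E(X_y^\top\tau_y\bar w)\Bigr|\le CK\,\mathbb E\Bigl\|\ell^{-d}\sum_{z\in\Lambda_\ell}\tau_z\bar w\Bigr\|+o(1).$$
The expectation on the right tends to zero as $\ell\to\infty$.

Let $\mu_n:=n^{-d}\sum_y\mathbb EX_y$, so that $\|\mu_n\|\le CK$. We have shown that
$$\alpha_n(g)=\Bigl\langle g,\;P_n-\sum_k\mu_{n,k}\psi_k\Bigr\rangle_*+o(1),\qquad g\in\mathcal G.$$
The second argument is a bounded sequence in $\mathcal H_S$. Along a subsequence it converges weakly to some $r^K\in\mathcal H_S$. By (14), $\|r^K\|_*\le C$ uniformly in $K$.

**Step 4: removing the truncation.** Fix $g\in\mathcal G$, and take a large $A$ such that $g$ is supported in $[-A,A]^J$. Whenever $\partial_e\tau_xg\ne0$, the edge $e$ is $A$-good. For large $n$, the function $G_n$ depends only on edges with both endpoints in $Q$.

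For such an edge $e$, let $\pi_e$ be the proportion of $y\in Q$ such that $|u_x-u_y|>Kn$ for some endpoint $x$ of $e$. Then $|\nabla_e(u-\chi)|\le\pi_e|\nabla_eu|$. By (9), (13) and Cauchy–Schwarz,
$$\bigl|n^{-d}\,\mathbb E\{G_nS(u)\}-\alpha_n(g)\bigr|\le C_gn^{-d}\sum_em_e(\mathbb E\pi_e)^{1/2}\le C_g\,\omega(K)^{1/2}+o(1),$$
where
$$\omega(K):=\limsup_n\frac1{|Q|^2}\sum_{x,y\in Q}\mathbb P(|u_x-u_y|>Kn).$$
Together with (11) and (12), this gives $|\langle g,r^K-r\rangle_*|\le C_g\,\omega(K)^{1/2}$.

By Lemma 11, $\omega(K)\to0$. Since $(r^K)$ is bounded and $\mathcal G$ is dense, $r^K$ converges weakly to $r$. A closed subspace is weakly closed, so $r\in\mathcal H_S$. ∎

**Lemma 8.** *If each $\chi_x\in C_c^\infty(\mathbb R^{E_n})$, then $\|S(\chi)\|_2^2\le\mathcal E(\chi)$. Equality holds if $\chi_x=D_x\Phi$ for some $\Phi\in C_c^\infty$.*

*Proof.* For smooth $V$, the commutator $D_xD_y^*-D_y^*D_x$ is multiplication by $\sum_e(\nabla_e\mathbb 1_x)(\nabla_e\mathbb 1_y)V''(\varepsilon_e)$. Two integrations by parts give
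$$\mathbb ES(\chi)^2=\sum_e\int(\nabla_e\chi)^2\,d\nu_e+\sum_{x,y}\mathbb E(D_y\chi_x\,D_x\chi_y).$$
For general convex $V$, mollify. Then $V$ converges locally uniformly, $V'$ converges almost everywhere and locally boundedly, and $V''$ converges vaguely. As $\chi$ has compact support, the identity passes to the limit. The inequality follows by Cauchy–Schwarz, and the equality because the $D_x$ commute. ∎

The next argument is standard; compare Cordero-Erausquin et al. (2004).

**Lemma 9.** *Every $R\in L^2(\mathbb R^{E_n},\mathbb P)$ with $\mathbb E(R\mid\mathcal C_n)=0$ is an $L^2$ limit of functions $\sum_xD_x^*D_x\Phi$ with $\Phi\in C_c^\infty$.*

*Proof.* It suffices to show that any $f\in L^2$ orthogonal to all these functions is $\mathcal C_n$-measurable. Write $\varepsilon=\kappa+\nabla t$, where $\kappa$ is a cycle and $t$ has zero sum. Then $\kappa$ generates $\mathcal C_n$. The joint density $\varrho$ is positive and locally Lipschitz, and
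$$\sum_xD_x^*D_x\Phi=-\varrho^{-1}\operatorname{div}_t(\varrho\operatorname{grad}_t\Phi).$$

Test against products $\Phi_1(\kappa)\Phi_2(t)$, with $\Phi_2$ in a countable dense family. For almost every $\kappa$, the function $W:=f\varrho$ of $t$ then solves $\Delta W=\operatorname{div}(W\operatorname{grad}\log\varrho)$ in distributions. Both $W$ and $W\operatorname{grad}\log\varrho$ are locally square-integrable, so $W\in H^1_{\mathrm{loc}}$. Hence $f\in H^1_{\mathrm{loc}}$ and $\operatorname{div}(\varrho\operatorname{grad}f)=0$.

Testing against $\zeta^2f$, for a smooth cutoff $\zeta$, gives
$$\int\zeta^2\|\operatorname{grad}f\|^2\varrho\,dt\le4\int\|\operatorname{grad}\zeta\|^2f^2\varrho\,dt.$$
Let $\zeta\uparrow1$ with $\|\operatorname{grad}\zeta\|_\infty\to0$. It follows that $f$ is constant in $t$. ∎

**Lemma 10.** *If $\nu([-A,A])>0$ and each $u_x\in C_c^\infty(\mathbb R^{E_n})$, then*
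$$\sum_e\mathbb E\bigl\{\mathbb 1_{\{e\text{ is }A\text{-good}\}}(\nabla_eu)^2\bigr\}\le C_A\,\mathcal E(u).$$

*Proof.* Let $x$ be an endpoint of $e$. Put $W:=\nabla_eu$, and let $v:=\pm\nabla\mathbb 1_x$, with the sign chosen so that $v_e=1$. If $x$ is $A$-good and $|s|\le A$, then
$$W(\varepsilon)^2\le2W\bigl(\varepsilon+(s-\varepsilon_e)v\bigr)^2+4A\int_{-2A}^{2A}(D_xW)^2(\varepsilon+tv)\,dt.$$
Integrate against $\nu(ds)$ over $[-A,A]$, and against $\mathbb P$ over the event that $x$ is $A$-good.

Only the coordinates incident to $x$ are shifted, and they stay in $[-3A,3A]$. There, $p$ is bounded above and away from zero. Changing variables therefore gives
$$\mathbb E\bigl(\mathbb 1_{\{x\text{ is }A\text{-good}\}}W^2\bigr)\le C_A\Bigl\{\int W^2\,d\nu_e+\mathbb E(D_xW)^2\Bigr\}.$$
Sum over all edges and their endpoints. ∎

**Lemma 11.** *If $u$ satisfies (13) for every large $A$, then $\omega(K)\to0$ as $K\to\infty$.*

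*Proof.* Two points of $Q$ can be joined by changing one coordinate at a time. It therefore suffices to treat a uniformly chosen pair $x,y\in Q$ on a common line in a fixed coordinate direction. Let $\Pi$ be the two-dimensional slice of $\Lambda_n$ containing this line and a second, fixed coordinate direction.

Call two edges of $\Pi$ adjacent if they lie on a common unit square, and let $\operatorname{dist}$ be the resulting graph distance. For an edge $z$, let $k_z$ be the size of its connected cluster of bad edges, with $k_z=0$ if $z$ is good.

At most $C^k$ connected sets of $k$ edges contain $z$. Each such set has at least $k/4$ distinct tails of the same parity, and sites of the same parity are good independently. Hence
$$\mathbb P(k_z\ge k)\le\bigl(Cq(A)^{1/4}\bigr)^k\le4^{-k},\qquad k\ge1,$$
when $A$ is large.

For an edge $z$ of the segment $[x,y]$, let $d_z\ge1$ be its position counted from the nearer end. The event $\Omega$ that $k_z<d_z$ for all such $z$ has probability at least $1-Cq(A)^{1/4}$. We claim that on $\Omega$,
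$$|u_x-u_y|\le\sum_{z\in[x,y]}\ \sum_{f\in\Pi}\mathbb 1_{\{\operatorname{dist}(f,z)\le k_z\}}\mathbb 1_{\{f\text{ is good}\}}|\nabla_fu|.\tag{15}$$

Fix $t$ strictly between $u_x$ and $u_y$, and consider the edges of $\Pi$ with exactly one endpoint in $\{u>t\}$. This set meets each unit square in an even number of edges, and it meets $[x,y]$ in an odd number. Some connected component $\Sigma$ of it has the same two properties. Consequently $\Sigma$ meets every path from $x$ to $y$ in $\Pi$. Choose $z\in\Sigma\cap[x,y]$.

Suppose that all edges of $\Sigma$ are bad. Their midpoints then lie within $\ell_\infty$ distance $k_z-1\le d_z-2$ of the midpoint of $z$. Consider the path that leaves $x$ perpendicularly to the segment, runs along the boundary of $\Pi$, and returns perpendicularly to $y$. Since $d_z\le n/6+1$ and $x,y\in Q$, this path avoids $\Sigma$, which is a contradiction.

So $\Sigma$ contains a good edge. The nearest one along $\Sigma$ is within distance $k_z$ of $z$, and its endpoints are separated by the level $t$. Integrating over $t$ proves (15).

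By Cauchy–Schwarz, the right side of (15) has expectation at most $\sum_{z\in[x,y]}\sum_{f\in\Pi}2^{-\operatorname{dist}(f,z)}m_f$. A given edge lies on the random segment with probability at most $Cn^{1-d}$. After averaging over $x$ and $y$, the expectation is therefore at most
$$Cn^{1-d}\sum_fm_f\le C_An,$$
by (13). Markov's inequality gives $\omega(K)\le Cq(A)^{1/4}+C_A/K$. Let $K\to\infty$ and then $A\to\infty$. ∎

## Appendix C. Proofs of Theorems 3 and 5 and Corollary 6

Put $F:=\langle j_a,\varepsilon\rangle$ and $R:=F-\mathbb E(F\mid\mathcal C_N)$. Since $\langle a,\theta\rangle=\langle j_a,Y\rangle-F$, the error $\langle a,\hat\theta^{\mathrm P}-\theta\rangle$ equals $R$. The posterior law of $\langle a,\theta-\hat\theta^{\mathrm P}\rangle$ is the conditional law of $-R$ given $\mathcal C_N$. Moreover,
$$\mathcal M_N(a)=\mathbb ER^2.\tag{16}$$

This is the classical minimaxity of the Pitman estimator (Girshick and Savage, 1951), and we recall the argument. The data are equivalent to their cycle sums together with $\theta+\mathsf L^+\nabla^*\varepsilon$. Give $\theta$ an isotropic Gaussian prior on the zero-sum subspace, with variance tending to infinity. The joint law of $\varepsilon$ and $\theta+\mathsf L^+\nabla^*\varepsilon$ then approaches a product law in total variation. After truncating $F$, it follows that the Bayes risk tends to $\mathbb ER^2$.

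These priors do not depend on $a$. Hence the minimax risk for the whole vector is the sum of (16) over an orthonormal basis of contrasts.

*Proof of Theorem 3.* Normalise so that $\rho(a)=1$, and put $j:=j_a$ and $h:=\mathsf L^+a$. Fix $\delta>0$. By Theorem 2, there are centred cycle functions $c_i$ and functions $\phi_i\in\mathcal D$ such that
$$\|\xi_i-c_i-r_i\|_*\le\delta,\qquad\|r_i-g_i\|_*\le\delta,\qquad\text{where }g_i:=\sigma_*^2\psi_i+D_0^*\phi_i.$$
Choose $\ell$ so that all edges involved in these functions have both endpoints in $B_\ell$, and define $j^\circ$ as in Lemma 7. Put
$$\chi_x:=\sigma_*^2h(x)+\sum_ij^\circ(x,i)\,\tau_x\phi_i.\tag{17}$$
Then
$$S(\chi)=U[j^\circ,g]+\sigma_*^2U[j-j^\circ,(\psi_i)].$$

Below, $o(1)$ denotes a quantity bounded by a function of $\gamma(a)$ that vanishes at infinity, for fixed $\delta$. Lemma 7 and (5) give $\bigl|\|S(\chi)\|_2-\sigma_*\bigr|\le C\delta+o(1)$. Lemma 7 also shows that
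$$W:=F-U[j^\circ,c]-S(\chi)=U[j^\circ,\xi-c-g]+U[j-j^\circ,(\xi_i-\sigma_*^2\psi_i)]$$
satisfies $\|W\|_2\le C\delta+o(1)$.

Now $U[j^\circ,c]$ is $\mathcal C_N$-measurable and $\mathbb E\{S(\chi)\mid\mathcal C_N\}=0$. Therefore $R-S(\chi)=W-\mathbb E(W\mid\mathcal C_N)$, and so
$$\|R-S(\chi)\|_2\le C\delta+o(1).\tag{18}$$
Thus $\bigl|\|R\|_2-\sigma_*\bigr|\le C\delta+o(1)$. Since $\delta$ is arbitrary, (16) completes the proof. ∎

*Proof of Theorem 5.* Keep the notation above. We have $D_xR=D_xF=a(x)$ and $\|a\|=\gamma(a)^{-1/2}\to0$. By (17) and Cauchy–Schwarz,
$$\sum_x\chi_xD_xR=\sigma_*^2+o(1),$$
uniformly in $\varepsilon$.

Apply (9) to $G=Be^{\mathrm itR}$, where $B$ is $\mathcal C_N$-measurable and $|B|\le1$. With (18), this gives
$$\bigl|\mathbb E\{Be^{\mathrm itR}(R-\mathrm it\sigma_*^2)\}\bigr|\le C\delta+(1+|t|)\,o(1).$$
Let $f_N(t):=\mathbb E(e^{\mathrm itR}\mid\mathcal C_N)$. Taking the supremum over $B$, and then letting $\delta\to0$, we obtain
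$$\mathbb E|f_N'(t)+t\sigma_*^2f_N(t)|\to0$$
locally uniformly in $t$. Solving this linear differential equation gives, for every $t_0$,
$$\mathbb E\sup_{|t|\le t_0}\bigl|f_N(t)-e^{-\sigma_*^2t^2/2}\bigr|\to0.$$

Every subsequence therefore has a further subsequence along which the conditional law of $R$ converges weakly to $\mathcal N(0,\sigma_*^2)$, almost surely. Here $\sigma_*>0$ by Theorem 4(ii). The conditional law is log-concave by Prékopa's theorem. Log-concave densities that converge weakly to a law with a density also converge in total variation (Cule and Samworth, 2010, Proposition 2). This proves the first assertion, and it shows that $R\xrightarrow{d}\mathcal N(0,\sigma_*^2)$.

Finally, $\langle a,\hat\theta-\hat\theta^{\mathrm P}\rangle$ is $\mathcal C_N$-measurable and hence orthogonal to $R$. Its second moment is the difference of the two risks, which tends to zero by Theorems 1 and 3. ∎

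*Proof of Corollary 6.* In the plane, the effective resistance between $x$ and $y$ is at least a constant multiple of $\log\|x-y\|$. Since $\|a\|^2=2$, part (i) follows from Theorem 3.

For (ii), take as contrasts the unit eigenvectors of $\mathsf L$ with non-zero eigenvalues
$$\lambda=4\sin^2\frac{\pi k}{2N}+4\sin^2\frac{\pi l}{2N},\qquad0\le k,l<N.$$
For these contrasts, $\rho=\gamma=1/\lambda$. Comparison with integrals gives
$$\sum\lambda^{-1}=\frac{N^2\log N}{2\pi}+O(N^2),\qquad\sum\lambda^{-3/4}=O(N^2).$$
For fixed $t$, the eigenvalues exceeding $1/t$ contribute $O(N^2)$ to the first sum. Summing Theorem 3 over the others gives the lower bound. Summing Theorem 1 over all eigenvectors gives the upper bound. ∎

## Appendix D. Proof of Theorem 4

*(i)* The inequality follows by taking $c=0$ in (4). Equality holds exactly when $\xi_1\perp\mathcal H_C$. For Gaussian errors, $\xi_1=\sigma^2\psi_1\in\mathcal H_S$, so this orthogonality follows from Theorem 2.

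For the converse, we use a functional equation in the manner of Kagan et al. (1965). Let $b$ and $b'$ be the anticlockwise unit flows around the unit squares in the $(1,2)$-plane with lower left corners $0$ and $\mathbf e_2$. On $1$-edges, the cycle $sb+tb'$ takes the values $s$, $t-s$ and $-t$.

Let $\varphi$ be the characteristic function of the errors, and put $\Psi:=\varphi'/\varphi$ near zero. Orthogonality of $\xi_1$ to the real and imaginary parts of $\exp(\mathrm i\langle sb+tb',\varepsilon\rangle)$ gives
$$\Psi(s)+\Psi(t-s)+\Psi(-t)=0$$
for small $s$ and $t$. Since $\Psi$ is odd and continuous, it is linear near zero. Thus $\varphi$ agrees near zero with a Gaussian characteristic function. The errors then have Gaussian moments, and so are Gaussian.

*(ii)* By Theorem 2 and (10),
$$\langle r_1,\psi_1+D_0^*\phi\rangle_*=\langle\xi_1,\psi_1+D_0^*\phi\rangle_*=1$$
for every $\phi\in\mathcal D$. Hence $\sigma_*>0$ and $\|\psi_1+D_0^*\phi\|_*\ge1/\sigma_*$. By (7), $r_1/\sigma_*^2$ is a limit of such elements, which proves the variational formula. Taking $\phi=0$ gives $1/\sigma_*^2\le I$.

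If equality holds, then $\langle\psi_1,D_0^*\phi\rangle_*=0$ for every $\phi\in\mathcal D$. Take $\phi=f(\xi_1)$ with $f\in C_c^\infty(\mathbb R)$. Only the edges $(0,1)$ and $(-\mathbf e_1,1)$ contribute to the inner product, and
$$0=\mathbb E\{(f'\psi-f\psi^2)(\xi_1)\}+I\,\mathbb Ef(\xi_1)=-\int f\,d\nu+I\int f(t)p(t)\,dt.$$
Thus $V''=I$ in distributions, and the errors are Gaussian. The converse follows from (i), since $\sigma^2=1/I$ for Gaussian errors.

*(iii)* A cycle function on $\mathbb Z^d$ is also a cycle function on $\mathbb Z^{d+1}$, and its translates in the new direction are independent. So $\|\xi_1-c\|_*$ is unchanged, and monotonicity follows from (4).

For the limit, fix $\delta>0$. By approximating $\psi/I$ in $L^2$ and using (8), choose $f\in C_c^\infty(\mathbb R)$ with $\mathbb Ef'(\xi_1)=1$ and $\operatorname{Var}f(\xi_1)\le1/I+\delta$.

There are $2(d-1)$ edge-disjoint paths of length three from $0$ to $\mathbf e_1$. Let $\zeta$ be the average of the signed error sums along them. Then $\xi_1-\zeta$ is a cycle sum, and it is zero in $\mathcal H$. Also $\zeta$ is independent of $\xi_1$, with $\mathbb E\zeta^2=O(d^{-1})$ and $\mathbb E\zeta^4=O(d^{-2})$.

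Take $c:=-f(\xi_1-\zeta)$. Taylor expansion gives
$$\xi_1-c=f(\xi_1)+(\xi_1-\zeta)+W_1+W_2,\qquad W_1:=\{1-f'(\xi_1)\}\zeta,\qquad|W_2|\le C_f\zeta^2.$$

Let $J$ consist of $(0,1)$ and the edges of the paths. If a function $W$ of the errors in $J$ has Hoeffding components $W_{J'}$, then
$$\|W\|_*^2\le\sum_{\emptyset\ne J'\subseteq J}n_{J'}\|W_{J'}\|_2^2,$$
where $n_{J'}$ is the number of translates of $J'$ contained in $J$.

The set $J$ has four $k$-edges for each $k\ne1$, and its $1$-edges have tails $0$ and $\pm\mathbf e_k$, $k\neq1$. Hence $n_{J'}\le2d$ for singletons, and $n_{J'}\le4$ otherwise. Since $W_1$ has no singleton components, both $\|W_1\|_*^2$ and $\|W_2\|_*^2$ are $O(d^{-1})$.

It follows that $\limsup_{d\to\infty}\sigma_*^2\le1/I+\delta$. As $\delta$ is arbitrary, part (ii) completes the proof. ∎
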